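# Beyond the 4/3 threshold for sums and products of integers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finite set $A\subset\mathbb Z$ satisfies
$$\max(|A+A|,|AA|)\ge |A|^{c-o(1)},\qquad c=\frac{\log 3}{\log(9/4)}=1.3547\ldots .$$
The previous record was $135/101=1.3366\ldots$, the latest refinement of Solymosi's exponent $4/3$. We also prove that, for fixed $k$ and large $A\subset \mathbb Z$, the $k$-fold sumset or the $k$-fold product set has at least $|A|^{\frac13\log k}$ elements. For large $k$ this statement is false over the reals. The proofs use no incidence geometry. They turn divisibility into linear equations and bound sumsets through vanishing orders of exponential polynomials.

## 1. Introduction

Erdős and Szemerédi [ES] conjectured that $\max(|A+A|,|AA|)\ge |A|^{2-o(1)}$ for finite $A\subset\mathbb Z$. This conjecture motivates the work of Shakan and Shkredov [SS] modulo a prime (see [Le] for recent results in that setting). Here we treat the original problem over the integers.

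Elekes [El] obtained the exponent $5/4$ and Solymosi [So] obtained $4/3$. Konyagin and Shkredov [KS] were the first to exceed $4/3$. The most recent records are:

| Source | Exponent |
|---|---|
| Rudnev–Stevens [RS] | $4/3+2/1167=1.3350\ldots$ |
| Bloom [Bl] | $4/3+2/951=1.3354\ldots$ |
| Cushman [Cu] | $4/3+10/4407=1.3356\ldots$ |
| Zhang–Wang–Zeng [ZWZ] | $4/3+1/303=1.3366\ldots$ |

All these bounds hold over $\mathbb R$, where Bloom, Sawin, Schildkraut and Zhelezov [BSSZ] have disproved the conjecture. Stronger bounds are known for integers with few prime factors [HRSZ, ABP, ZZW]. To my knowledge, no better exponent was known for arbitrary sets of integers than for sets of reals.

**Theorem 1.1.** *For every $\varepsilon>0$ and every finite $A\subset\mathbb Z$,*
$$|A\pm A|\,|AA|\gg_\varepsilon |A|^{\frac{\log 3}{\log (3/2)}-\varepsilon}.$$
*In particular, $\max(|A+A|,|AA|)\gg|A|^{1.3547}$.*

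Write $kA$ and $A^{(k)}$ for the $k$-fold sumset and product set. Bourgain and Chang [BC] proved that $\max(|kA|,|A^{(k)}|)\ge|A|^{b(k)}$ for $A\subset\mathbb Z$, with $b(k)\to\infty$. Pálvölgyi and Zhelezov [PZ] obtained $b(k)\gg\log k/\log\log k$. Over $\mathbb R$, no order of growth larger than $\log k/\log\log k$ is possible, even for fixed $k$ and arbitrarily large $A$ [BSSZ]. We show that the integers behave differently.

**Theorem 1.2.** *For every $k\ge2$ and every finite $A\subset\mathbb Z$,*
$$|kA|\,|A^{(k)}|\gg_k|A|^{1+\frac23\log k}.$$

We also obtain a strong "few products, many sums" estimate.

**Theorem 1.3.** *If $A\subset\mathbb Z$ is finite and $|AA|\le K|A|$, then $|A\pm A|\gg_\varepsilon K^{-2.27}|A|^{2-\varepsilon}$.*

In [BC, PZ] the power of $K$ grows as $\varepsilon\to0$. An absolute but much larger power follows from [GGMT] combined with [Ch].

The Erdős–Szemerédi conjecture itself remains open, and we claim no new bound over $\mathbb R$ or $\mathbb F_p$.

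**Outline.** Reveal the valuations $v_p(x)$ of a random $x\in A$ one prime at a time. We attach a *cost* to the resulting tree.

- If the cost is large, a coupling argument shows that $AA$ is large (§6).
- If the cost is small, a large part of $A$ is covered by sets whose elements are distinguished by few divisibility conditions (§5).
- After passing to subsets, these conditions become hyperplanes in a lattice that models $A+A$ exactly (§4). This uses the fact that only boundedly many primes are small.
- Low-degree polynomials then separate many points of the model, which forces a large sumset (§3).

Valuation trees appear in [Ch, BC, PZ]. The minimal-ratio device in §4 is in the spirit of Petridis [Pe]. Leading terms of spaces of functions are used in [dBR, KK], and a related method for sumsets is due to Luo [Lu]. Apart from textbook results, the only external input is inequality (6.2).

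**Conventions.** Logarithms are natural. Sets to be added or multiplied are finite and nonempty, and probability distributions have finite support. We write $H$ for Shannon entropy and $h_b$ for the binary entropy function. We put $\pi(>j)=\sum_{l>j}\pi(l)$.

## 2. Parameters and a coupling lemma

For $t\ge0$ let $g(t)=(1+t)\log(1+t)-t\log t$. Then
$$g'(t)=\log(1+1/t),\qquad g(t)-tg'(t)=\log(1+t),\qquad g(t)=(1+t)\,h_b\!\left(\tfrac1{1+t}\right).$$
For $0<q<1$ put
$$G_q(t)=\max_{0\le u\le t}\big(g(u)+u\log q\big)=\begin{cases}g(t)+t\log q,& t\le q/(1-q),\\ -\log(1-q),& t\ge q/(1-q).\end{cases}$$
This function is concave in $t$ and nondecreasing in both $t$ and $q$.

**Definition 2.1.** A tuple $(\gamma_1,\gamma_2,a_1,a_2)$ is *$q$-admissible* if $\gamma_i>0$, $\gamma_1+\gamma_2=1$, $a_i\ge0$, $\theta_i:=\gamma_i+a_i<1$, and
$$g(t_1+t_2)\ge\sum_{i=1}^2\big(\gamma_i\, g(t_i)+a_iG_q(t_i)\big)\qquad\text{for all }t_1,t_2\ge0. \tag{2.1}$$

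For such a tuple we always write $a=a_1+a_2$ and $\theta=\max(\theta_1,\theta_2)$. Thus $\theta_1+\theta_2=1+a$, $a<1$ and $1/2\le\theta<1$. Admissibility is preserved when $q$ decreases. Implied constants may depend on the tuple and on $q$.

**Lemma 2.2.** *For $u>0$ define $a=a(u)$ and $q=q(u)$ by*
$$1+a=\frac{\log(1+2u)}{\log(1+u)},\qquad a\log(1/q)=(1+a)g'(u)-2g'(2u).$$
*Then $0<q<1$, and $(\frac12,\frac12,\frac a2,\frac a2)$ is $q$-admissible.*

*Proof.* Since $1+u<1+2u<(1+u)^2$, we have $0<a<1$. Let
$$F(t)=g(2t)-(1+a)g(t)+at\log(1/q).$$
The definitions give $F(0)=0$, $F'(u)=0$ and $F(u)-uF'(u)=0$. Also
$$F''(t)=\frac{2at-(1-a)}{t(1+t)(1+2t)}.$$
So $F$ is strictly concave on $[0,t_0]$ and convex on $[t_0,\infty)$, where $t_0=(1-a)/(2a)$.

As $F(0)=F(u)=F'(u)=0$, strict concavity forces $u>t_0$. Convexity gives $F\ge0$ on $[t_0,\infty)$, and concavity then gives $F\ge0$ on $[0,t_0]$. Letting $t\to\infty$ shows that $q<1$.

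The function $g(2t)-g(t)$ is increasing, so $F\ge0$ implies $g(2t)\ge g(t)+aG_q(t)$. Apply this at $t=(t_1+t_2)/2$ and use the concavity of $g+aG_q$. ∎

**Lemma 2.3.** *Let $j\ge1$, $\gamma=1/(j+1)$ and $a=\gamma(1+\log j)\log2$. Then $(\gamma,1-\gamma,a,0)$ is $\frac12$-admissible.*

*Proof.* We have $a\le\gamma j\log 2<1-\gamma$, so $\theta_1<1$. The function $\psi(t)=tg'(t)$ is increasing. For $t\le1$ we have $t\le\psi(t)/\log2$, and hence
$$G_{1/2}(t)=\psi(t)+\log(1+t)-t\log 2\le\psi(t)+t(1-\log2)\le\psi(t)/\log 2 .$$
By monotonicity, $G_{1/2}\le\psi/\log2$ everywhere.

Inequality (2.1) is trivial if $t_1=0$. Otherwise write $t_1=t$ and $t_1+t_2=\lambda t$. Then
$$g(\lambda t)-g(t)\ge\psi(t)\log\lambda,\qquad g(\lambda t)-g(t_2)\ge tg'(\lambda t)\ge\psi(t)/\lambda .$$
The expression $\gamma\log\lambda+(1-\gamma)/\lambda$ is least at $\lambda=j$. Therefore
$$g(t_1+t_2)-\gamma g(t_1)-(1-\gamma)g(t_2)\ge\gamma(1+\log j)\psi(t)\ge aG_{1/2}(t).\qquad∎$$

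For a distribution $\pi$ on $\mathbb Z$ and a function $f$ with $f(0)=0$, put
$$I_f(\pi)=\sum_{j\in\operatorname{supp}\pi}\pi(j)\,f\!\left(\frac{\pi(>j)}{\pi(j)}\right).$$
Let $j$ be the least point of the support. Write $\pi=(\delta_j+t\pi^+)/(1+t)$, where $\pi^+$ is $\pi$ conditioned on exceeding $j$. For a point mass, $t=0$ and terms involving $\pi^+$ are omitted. Then
$$(1+t)I_f(\pi)=f(t)+tI_f(\pi^+). \tag{2.2}$$
Entropy obeys the same recursion with $f=g$, so $I_g(\pi)=H(\pi)$.

**Lemma 2.4.** *Suppose $f_i(0)=0$ and $g(t_1+t_2)\ge f_1(t_1)+f_2(t_2)$ for all $t_1,t_2\ge0$. Then any distributions $\pi_1,\pi_2$ on $\mathbb Z$ have a coupling $(J_1,J_2)$ with*
$$H(J_1+J_2)\ge I_{f_1}(\pi_1)+I_{f_2}(\pi_2).$$

*Proof.* We induct on the total size of the supports. The case of two point masses is trivial. Otherwise write $\pi_i=(\delta_{j_i}+t_i\pi_i^+)/(1+t_i)$ and define the coupling recursively by
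$$\kappa(\pi_1,\pi_2)=\frac{\delta_{(j_1,j_2)}+t_1\kappa(\pi_1^+,\pi_2)+t_2\kappa(\pi_1,\pi_2^+)}{1+t_1+t_2}.$$
Its marginals are $\pi_1$ and $\pi_2$. The sum equals $j_1+j_2$ in the first component and exceeds it in the other two. By concavity of entropy and the induction hypothesis, $(1+t_1+t_2)H(J_1+J_2)$ is at least
$$g(t_1+t_2)+t_1\big(I_{f_1}(\pi_1^+)+I_{f_2}(\pi_2)\big)+t_2\big(I_{f_1}(\pi_1)+I_{f_2}(\pi_2^+)\big).$$
By the hypothesis and (2.2), this is at least $(1+t_1+t_2)(I_{f_1}(\pi_1)+I_{f_2}(\pi_2))$. ∎

**Sequential coupling.** Two random vectors $X_1,X_2\in\mathbb Z^r$ with prescribed laws can be coupled one coordinate at a time. Given the first $l-1$ coordinates of both, take the law of $X_{i,l}$ conditioned on the earlier coordinates of $X_i$, and choose any coupling of these two laws. The resulting vectors have the prescribed laws. Since conditioning reduces entropy, the chain rule gives
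$$H(X_1+X_2)\ge\sum_{l}H\big(X_{1,l}+X_{2,l}\mid X_{1,<l},X_{2,<l}\big). \tag{2.3}$$

The *degree* of a vector in $\mathbb Z_{\ge0}^r$ is the sum of its coordinates.

**Corollary 2.5.** *Fix a $q$-admissible tuple and let $D_1,D_2\subset\mathbb Z_{\ge0}^r$. Suppose that, whenever $a_i>0$, all elements of $D_i$ have degree at most $d$. Then*
$$|D_1+D_2|\ge|D_1|^{\theta_1}|D_2|^{\theta_2}q^{ad}.$$

*Proof.* Lemma 2.4 applies to $f_i(t)=\theta_ig(t)+a_it\log q$. If $J\ge0$ has law $\pi$, then $\sum_{j\in\operatorname{supp}\pi}\pi(>j)\le\mathbb EJ$. Hence $I_{f_i}(\pi)\ge\theta_iH(J)+a_i(\log q)\,\mathbb EJ$. Couple the uniform distributions on $D_1$ and $D_2$ sequentially using Lemma 2.4, and apply (2.3). ∎

## 3. Sumsets and Hilbert functions

For finite $C\subset\mathbb Z^r$, let $\mathrm{HF}_C(d)$ be the dimension of the space of functions $C\to\mathbb R$ given by polynomials of degree at most $d$.

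**Proposition 3.1.** *Fix a $q$-admissible tuple, an integer $d\ge0$ and a real $N\ge1$. Let $A_1,A_2\subset\mathbb Z^r$. Suppose that, whenever $a_i>0$, every $C\subset A_i$ has $\mathrm{HF}_C(d)\ge|C|/N$. Then*
$$|A_1+A_2|\ge\tfrac1{16}|A_1|^{\theta_1}|A_2|^{\theta_2}\,(q^d/N)^{a}.$$

*Proof.* Suppose first that the smaller set, say $A_1$, has fewer than $2N$ elements. Then
$$|A_1|^{\theta_1}|A_2|^{\theta_2}=|A_1|^a|A_1|^{1-\theta_2}|A_2|^{\theta_2}\le(2N)^a|A_2|,$$
and the claim follows. We may therefore assume that $k_i:=\lfloor|A_i|/(2N)\rfloor\ge|A_i|/(4N)$ for both $i$.

Let $V_i$ be the span of the functions $y\mapsto e^{\langle x,y\rangle}$ on $\mathbb R^r$, for $x\in A_i$. Then $\dim V_i=|A_i|$. All products $f_1f_2$ with $f_i\in V_i$ lie in a space of dimension $|A_1+A_2|$. We will find many linearly independent products.

*Step 1: Taylor expansion at a generic point.* Suppose $a_i>0$, and let $U\subset V_i$ be a nonzero subspace. We claim that the map
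$$U\ni f\longmapsto(\partial^mf(y))_{\deg m\le d} \tag{3.1}$$
has rank at least $\dim U/N$ for all $y$ in a dense open set.

Choose $\xi\in\mathbb R^r$ such that $\langle\cdot,\xi\rangle$ is injective on $A_i$. Gaussian elimination gives a basis $(f_x)_{x\in C}$ of $U$, indexed by a subset $C\subset A_i$, in which $f_x$ is $e^{\langle x,y\rangle}$ plus a combination of exponentials $e^{\langle x',y\rangle}$ with $\langle x',\xi\rangle<\langle x,\xi\rangle$. Hence
$$e^{-T\langle x,\xi\rangle}(\partial^mf_x)(T\xi)\to x^m\qquad(T\to\infty).$$
The limit matrix $(x^m)_{x\in C,\,\deg m\le d}$ has rank $\mathrm{HF}_C(d)\ge\dim U/N$. So some minor of (3.1) of order $\mathrm{HF}_C(d)$ is a nonzero analytic function of $y$. This proves the claim.

*Step 2: a filtration.* Order $\mathbb Z_{\ge0}^r$ by degree, breaking ties lexicographically. For a nonzero analytic function $f$, let $\nu_y(f)$ be the least exponent in its Taylor series at $y$. Then $\nu_y(ff')=\nu_y(f)+\nu_y(f')$. On a finite-dimensional space $U$, the function $\nu_y$ takes exactly $\dim U$ values. The number of these values with degree at most $d$ is the rank of (3.1).

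Put $U_{i,1}=V_i$. For $j=1,\dots,\lceil N\rceil$ we proceed as follows. Inductively,
$$\dim U_{i,j}=|A_i|-(j-1)k_i\ge|A_i|/2\ge k_i .$$
By Step 1, choose $y_j$ at which (3.1) has rank at least $k_i$ on $U_{i,j}$ for each $i$ with $a_i>0$. For $i=1,2$, let $D_{i,j}$ consist of the $k_i$ least values of $\nu_{y_j}$ on $U_{i,j}$, and set
$$U_{i,j+1}=\{0\}\cup\{f\in U_{i,j}\setminus\{0\}:\nu_{y_j}(f)>\max D_{i,j}\}.$$
This is a subspace of codimension $k_i$ in $U_{i,j}$. If $a_i>0$, all elements of $D_{i,j}$ have degree at most $d$.

*Step 3: independent products.* For each $j$ and each $m\in D_{1,j}+D_{2,j}$, choose $F_{j,m}=f_1f_2$ with $f_i\in U_{i,j}$ and $\nu_{y_j}(F_{j,m})=m$. If $j'>j$, then
$$\nu_{y_j}(F_{j',m'})>\max D_{1,j}+\max D_{2,j}.$$
Suppose the $F_{j,m}$ satisfied a nontrivial linear relation. Take the least $j$ occurring in it, and then the least $m$ occurring with that $j$. Only $F_{j,m}$ contributes to the coefficient of $(y-y_j)^m$, which is a contradiction.

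Thus the $F_{j,m}$ are linearly independent. By Corollary 2.5,
$$|A_1+A_2|\ge\sum_j|D_{1,j}+D_{2,j}|\ge N\Big(\frac{|A_1|}{4N}\Big)^{\theta_1}\Big(\frac{|A_2|}{4N}\Big)^{\theta_2}q^{ad}.$$
Since $\theta_1+\theta_2=1+a<2$, the proposition follows. ∎

## 4. Making divisibility linear

We say that an integer *splits* a set if it divides some but not all of its elements.

**Lemma 4.1.** *Fix an admissible tuple and $\varepsilon>0$. Let $A_1,A_2\subset\mathbb Z\setminus\{0\}$ and let $S$ be a finite set of primes. There are nonempty subsets $A_i'\subset A_i$ with the following properties.*

*(i) We have*
$$\frac{|A_1'+A_2'|}{|A_1'|^{\theta_1}|A_2'|^{\theta_2}}\ll_\varepsilon e^{\varepsilon|S|}\frac{|A_1+A_2|}{|A_1|^{\theta_1}|A_2|^{\theta_2}}.$$

*(ii) Whenever $p\in S$ and $p^j$ splits $A_1'$ or $A_2'$, there is a map $\ell_{p^j}:\mathbb Z\to\mathbb Z$ that vanishes exactly on $p^j\mathbb Z$ and satisfies*
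$$\ell_{p^j}(x+y)=\ell_{p^j}(x)+\ell_{p^j}(y)\qquad(x\in A_1',\ y\in A_2').$$

*Proof.* Choose nonempty $B_i\subset A_i$ minimising $|B_1+B_2|/(|B_1|^{\theta_1}|B_2|^{\theta_2})$. Let $X_i$ be uniform on $B_i$, and put $\beta=\theta/(1-\theta)\ge1$.

*Step 1: residues are concentrated.* For a modulus $Q$, let
$$R_i(Q)=\sum_{z\bmod Q}\mathbb P(X_i\equiv z)^\theta,\qquad\mu_i=\max_z\mathbb P(X_i\equiv z).$$
Add the most popular class of $B_1$ to each class of $B_2$. The resulting sumsets are disjoint subsets of $B_1+B_2$. By minimality, subsets of relative densities $\delta_1,\delta_2$ have a sumset of size at least $(\delta_1\delta_2)^\theta|B_1+B_2|$. Therefore $\mu_1^\theta R_2(Q)\le1$. Symmetrically, $\mu_2^\theta R_1(Q)\le1$.

We also have $R_i(Q)\ge\mu_i^{\theta-1}$. If $\mu_1\ge\alpha$, it follows in turn that $R_2(Q)\le\alpha^{-\theta}$, that $\mu_2\ge\alpha^\beta$, and that $R_1(Q)\le\alpha^{-\beta}$. By symmetry,
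$$\max_i\mathbb P(Q\text{ divides }X_i)\ge\alpha\quad\Longrightarrow\quad R_1(Q),\,R_2(Q)\le\alpha^{-\beta}. \tag{4.1}$$

*Step 2: valuations are concentrated.* Let $\pi$ be the law of $v_p(X_i)$. For $k\ge0$ put
$$E_k=\{j\ge0:2^{-k-1}<\mathbb P(v_p(X_i)\ge j)\le2^{-k}\}.$$
Then $\pi(E_k)\le2^{-k}$. Suppose $E_k$ is nonempty, and let $j^*=\max E_k$. The events $\{v_p=j\}$ for $j<j^*$, and the event $\{v_p\ge j^*\}$, are disjoint unions of classes modulo $p^{j^*}$. By (4.1) and the subadditivity of $x^\theta$,
$$\sum_{j\in E_k}\pi(j)^\theta\le R_i(p^{j^*})\le2^{(k+1)\beta}.$$
Put $\lambda=1/(2\beta+2)$ and $\vartheta=\lambda\theta+1-\lambda<1$. Hölder's inequality on each $E_k$ gives
$$\sum_j\pi(j)^\vartheta\le\sum_{k\ge0}2^{(k+1)\beta\lambda-k(1-\lambda)}\le\sum_{k\ge0}2^{(1-k)/2}<5. \tag{4.2}$$

*Step 3: recording exceptions.* Suppose a random variable $W$ satisfies $\sum_w\mathbb P(W=w)^\omega\le R$, where $0<\omega<1$. Let $E$ be a set of values with total probability at most $\delta$. The variable equal to $W$ on $E$ and to a new symbol $*$ otherwise has entropy at most
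$$\delta+O_\omega(\sqrt{R\delta}). \tag{4.3}$$
This follows from $x\log(1/x)\ll_\omega x^{(1+\omega)/2}$ and Cauchy–Schwarz.

We will choose small constants $\delta$ and $\eta$, in that order. For $p\in S$, let $j_p\ge0$ be the largest integer with $\max_i\mathbb P(v_p(X_i)\ge j_p)\ge\delta$. For each $i$ and each $p\in S$ we make two records.

* The first is $v_p(X_i)$ if this exceeds $j_p$, and $*$ otherwise. By (4.2) and (4.3), its entropy is at most $\varepsilon/4$ when $\delta$ is small enough.
* The second is the class of $X_i$ modulo $p^{j_p}$ if that class has probability less than $\eta$, and $*$ otherwise. By (4.1), such classes have total probability at most $\delta^{-\beta}\eta^{1-\theta}$. By (4.3), this record has entropy at most $\varepsilon/4$ when $\eta$ is small enough.

Both constants depend only on $\varepsilon$ and $\theta$. Put $M=\lfloor2/\eta\rfloor$. For each $p\in S$ with $p\le5^M$, we also record $v_p(X_i)$ in full. By (4.2), these last records have total entropy $O_\varepsilon(1)$.

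Let $A_i'\subset B_i$ be the set on which the complete record takes its most likely value. A random variable with entropy $h$ has an atom of probability at least $e^{-h}$. So $|A_i'|\gg_\varepsilon e^{-\varepsilon|S|/2}|B_i|$, which gives (i).

*Step 4: the linear maps.* Suppose $p\in S$ and $p^j$ splits $A_i'$. Then $v_p$ is not constant on $A_i'$. Hence $p>5^M$, and the first record at $p$ is $*$, so $j\le j_p$. By the second records, $A_1'\cup A_2'$ meets at most $M$ classes modulo $p^j$.

Dirichlet's theorem gives an integer $1\le b\le5^M$ such that $bx/p^j$ is within $1/5$ of an integer for every $x\in A_1'\cup A_2'$. Let $\ell_{p^j}(x)$ be the representative of $bx$ modulo $p^j$ in $(-p^j/2,p^j/2]$. Since $p\nmid b$, this map vanishes exactly on $p^j\mathbb Z$. It is additive on $A_1'\times A_2'$ because $2/5<1/2$. ∎

**Definition 4.2.** A set $T$ of nonzero integers is *$(S,d)$-triangular* if it can be ordered so that the following holds. For each $x\in T$ there is $P_x\subset S$ with $|P_x|\le d$ such that every later $y\in T$ has $v_p(y)>v_p(x)$ for some $p\in P_x$.

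A set is *$(S,d,N)$-regular* if each of its subsets $C$ contains an $(S,d)$-triangular set of size at least $|C|/N$.

**Proposition 4.3.** *Fix a $q$-admissible tuple and $\varepsilon>0$. Let $N\ge1$ and $A_1,A_2\subset\mathbb Z\setminus\{0\}$. Suppose that $A_i$ is $(S,d,N)$-regular whenever $a_i>0$. Then*
$$|A_1+A_2|\gg_\varepsilon e^{-\varepsilon|S|}|A_1|^{\theta_1}|A_2|^{\theta_2}(q^d/N)^a .$$

*Proof.* Apply Lemma 4.1. Define an injection $\phi:\mathbb Z\to\mathbb Z^r$ by $\phi(x)=(x,(\ell_Q(x))_Q)$, where $Q$ runs over the prime powers in (ii). Then $|\phi(A_1')+\phi(A_2')|=|A_1'+A_2'|$.

Let $T\subset A_i'$ be $(S,d)$-triangular, and let $x\in T$. Multiply together the coordinates $\ell_Q$ for which $Q=p^{v_p(x)+1}$, $p\in P_x$, and $Q$ divides some element of $A_i'$. Each such $Q$ splits $A_i'$, so these coordinates exist. The product is a polynomial of degree at most $d$. It is nonzero at $\phi(x)$ and zero at $\phi(y)$ for every later $y\in T$.

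These polynomials form a triangular system, so $\mathrm{HF}_{\phi(T)}(d)=|T|$. Regularity now shows that Proposition 3.1 applies to $\phi(A_1')$ and $\phi(A_2')$. Combine its conclusion with (i). ∎

## 5. The cost of the valuation tree

Fix $0<q<1$. For a distribution $\pi$ on $\mathbb Z$, define
$$c(\pi)=\min_\rho\Big(-\sum_j\pi(j)\log w_\rho(j)\Big),\qquad w_\rho(j)=\rho(j)+q\,\rho(>j),$$
where $\rho$ ranges over probability distributions on $\operatorname{supp}\pi$. The minimum exists by compactness.

**Lemma 5.1.**

*(a) $0\le c(\pi)\le\min(H(\pi),\log(1/q))$.*

*(b) $c((1-\tau)\pi^0+\tau\pi^1)\le(1-\tau)c(\pi^0)+\tau c(\pi^1)+h_b(\tau)$ for $0<\tau<1$.*

*(c) $c(\pi)\le I_{G_{1-q}}(\pi)$.*

*Proof.* For (a), note that $w_\rho\le1$, and take $\rho=\pi$ or the point mass at the top of the support. For (b), take the corresponding mixture of the minimisers for $\pi^0$ and $\pi^1$.

For (c), induct on the size of the support. Both sides vanish for a point mass. Otherwise write $\pi=(\delta_j+t\pi^+)/(1+t)$. Take $\rho=(1-\sigma)\delta_j+\sigma\rho^+$, where $\rho^+$ is a minimiser for $\pi^+$. This gives
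$$(1+t)c(\pi)\le-\log\big(1-\sigma(1-q)\big)-t\log\sigma+t\,c(\pi^+).$$
With $\sigma=\min\big(1,\frac t{(1+t)(1-q)}\big)$, the first two terms on the right sum to $G_{1-q}(t)$. Now use (2.2). ∎

Let $A$ be a set of positive integers and let $X$ be uniform on $A$. A *node at $p$* is a class of elements of $A$ having the same valuations at all primes less than $p$. Let $\pi_{p,x}$ be the law of $v_p(X)$ conditioned on the node at $p$ that contains $x$. Only finitely many primes matter. By unique factorisation and the chain rule,
$$\sum_p\mathbb E\,H(\pi_{p,X})=\log|A|. \tag{5.1}$$
For a finite set $S$ of primes, define the *cost*
$$m_S(A)=\sum_{p\in S}\mathbb E\,c(\pi_{p,X})+\sum_{p\notin S}\mathbb E\,H(\pi_{p,X}).$$
By Lemma 5.1(a), $0\le m_S(A)\le\log|A|$.

**Lemma 5.2.** *There are $d\ge0$, $N\ge1$ and an $(S,d,N)$-regular subset $A^*\subset A$ with*
$$|A^*|\ge\frac{|A|}{(1+\log|A|)(1+|S|)},\qquad Nq^{-d}=(1+|S|)\,e^{m_S(A)+1}.$$

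*Proof.* At every node, independently choose a random threshold. If the node is at $p\in S$ and has law $\pi$, draw the threshold from a minimiser $\rho$ for $c(\pi)$. If $p\notin S$, draw it from $\pi$.

Say that $x$ *survives* if, at each of its nodes, $v_p(x)$ is at most the threshold when $p\in S$, and equal to the threshold when $p\notin S$. For a survivor $x$, let $P_x\subset S$ be the set of primes at which the inequality is strict.

For each $d$, the survivors with $|P_x|=d$ form an $(S,d)$-triangular set. Indeed, order them lexicographically by their valuation vectors. Let $y$ be later than $x$, and let $p$ be the first prime at which they differ. They share a node at $p$, and $v_p(x)<v_p(y)$. Since both survive, we must have $p\in S$ and $p\in P_x$.

Put $w(x)=\mathbb E[\mathbf 1_{x\text{ survives}}\,q^{|P_x|}]\le1$. By independence, $w(x)$ is the product of the factors $w_\rho(v_p(x))$ for $p\in S$ and $\pi_{p,x}(v_p(x))$ for $p\notin S$. So the average of $-\log w(x)$ over $A$ is $m=m_S(A)$.

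By Markov's inequality, at least $|A|/(m+1)$ elements have $w(x)\ge e^{-m-1}$. For each such $x$, some $d\in\{0,\dots,|S|\}$ satisfies
$$\mathbb P(x\text{ survives and }|P_x|=d)\ge\frac{q^{-d}e^{-m-1}}{1+|S|}.$$
Choose $d$ that works for the largest number of these elements, and let $A^*$ be the set of those elements. Define $1/N$ to be the right-hand side, so that $N\ge1$. For any $C\subset A^*$, the expected number of survivors in $C$ with $|P_x|=d$ is at least $|C|/N$. Hence $A^*$ is regular. ∎

**Proposition 5.3 (sums).** *Fix a $q$-admissible tuple and $\varepsilon>0$. Let $A$ be a set of positive integers. Suppose either that $B=\pm A$, or that $a_2=0$ and $B\subset\mathbb Z\setminus\{0\}$ is arbitrary. Then, for every finite set $S$ of primes,*
$$\log|A+B|\ge\theta_1\log|A|+\theta_2\log|B|-a\,m_S(A)-\varepsilon(|S|+\log|A|)-O_\varepsilon(1).$$

*Proof.* Take $A^*$ from Lemma 5.2. Apply Proposition 4.3, with $\varepsilon/2$, to $(A^*,\pm A^*)$ in the first case and to $(A^*,B)$ in the second. The remaining losses are $O(1+\log(1+|S|)+\log(1+\log|A|))$, and they are absorbed by the error terms. ∎

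## 6. Product sets

Throughout this section we fix a **$(1-q)$-admissible** tuple. The costs $c$ and $m_S$ are still defined using $q$.

Proposition 5.3 is useful when $|S|=O(\log|A|)$. We therefore have to show that the many primes of small average entropy can be left out of $S$. This needs two lemmas. The first is similar to [ZZW, Lemma 2.1].

**Lemma 6.1.** *There is $\eta=\eta(\theta)>0$ with the following property. If $J_1,J_2$ are independent integer random variables with entropies $h_1,h_2$, and $\min(h_1,h_2)\le\eta$, then $H(J_1+J_2)\ge\theta(h_1+h_2)$.*

*Proof.* We have $H(J_1+J_2)\ge\max(h_1,h_2)$. This suffices unless $\min(h_1,h_2)>(1-\theta)(h_1+h_2)$. So we may assume that $h_1+h_2\le\eta/(1-\theta)$.

Translate each $J_i$ so that its most likely value is $0$, and put $u_i=\mathbb P(J_i\ne0)$. Then $u_i\le h_i$ and $u_i\log(1/u_i)\le h_i$. Hence $u_i=o(h_i)$, uniformly as $\eta\to0$.

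To recover $(J_1,J_2)$ from the sum, first record whether both are nonzero. If so, record $J_1$. If exactly one is nonzero, record which. This shows that
$$H(J_1,J_2\mid J_1+J_2)\le h_b(u_1u_2)+u_2h_1+(u_1+u_2)\log2 .$$
Since $h_b(u_1u_2)\le2\sqrt{u_1u_2}\le u_1+u_2$, the right side is at most $(1-\theta)(h_1+h_2)$ when $\eta$ is small. ∎

Put $\Phi_i(\pi)=\gamma_iH(\pi)+a_ic(\pi)$. By Lemma 5.1(a), $\Phi_i(\pi)\le\theta_iH(\pi)$.

**Lemma 6.2.** *For every $\delta>0$ there is $s\in(1,2)$ such that any distributions $\pi_1,\pi_2$ on $\mathbb Z$, with entropies $h_1,h_2$, have a coupling satisfying*
$$H(J_1+J_2)\ge\Phi_1(\pi_1)+\Phi_2(\pi_2)-\delta(h_1+h_2)$$
*and*
$$\mathbb E\,f_1(J_1)f_2(J_2)\le\|f_1\|_{L^s(\pi_1)}\|f_2\|_{L^s(\pi_2)}\qquad\text{for all }f_1,f_2\ge0. \tag{6.1}$$

*Proof.* Put $L=\log(1/q)$. The independent coupling satisfies (6.1) for every $s\ge1$. By Lemma 5.1(a), it also satisfies
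$$H(J_1+J_2)\ge\max(h_1,h_2)\ge\Phi_1(\pi_1)+\Phi_2(\pi_2)-L. \tag{$*$}$$
So it suffices when $h_1+h_2\ge L/\delta$. By Lemma 6.1, it also suffices when $\min(h_1,h_2)\le\eta$. We may therefore assume that $\eta\le h_i\le L/\delta$ for both $i$.

*The coupling.* Fix $\tau\in(0,\frac12)$ with $2h_b(\tau)+\tau L\le\delta\eta$, and put $\zeta=e^{-2L/(\delta\tau)}$. The atoms of $\pi_i$ with mass less than $\zeta$ have total mass at most $h_i/\log(1/\zeta)\le\tau/2$. Let $\pi_i^0$ be $\pi_i$ conditioned on the other atoms. Then
$$\pi_i=(1-\tau)\pi_i^0+\tau\pi_i^1$$
for a distribution $\pi_i^1$ with $\pi_i/2\le\pi_i^1\le\pi_i/\tau$.

Apply Lemma 2.4 to $\pi_1^0,\pi_2^0$ with $f_i=\gamma_ig+a_iG_{1-q}$. By Lemma 5.1(c), we obtain a coupling $\kappa^0$ whose sum has entropy at least $\Phi_1(\pi_1^0)+\Phi_2(\pi_2^0)$. We use
$$\kappa=(1-\tau)\kappa^0+\tau\,\pi_1^1\otimes\pi_2^1 .$$
By concavity of entropy and ($*$), its sum has entropy at least
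$$\sum_i\big((1-\tau)\Phi_i(\pi_i^0)+\tau\Phi_i(\pi_i^1)\big)-\tau L\ \ge\ \sum_i\Phi_i(\pi_i)-2h_b(\tau)-\tau L .$$
Here we used Lemma 5.1(b) and the same standard inequality for $H$. By the choice of $\tau$, this proves the entropy bound.

*Proof of (6.1).* The density of $\kappa$ with respect to $\pi_1\otimes\pi_2$ lies between $\lambda:=\tau/4$ and $\zeta^{-2}+\tau^{-1}$. Thus
$$\kappa=\lambda\,\pi_1\otimes\pi_2+(1-\lambda)\kappa',$$
where $\kappa'$ is a coupling with density at most $\Lambda:=2(\zeta^{-2}+\tau^{-1})$.

The bilinear form $\mathbb E_{\kappa'}f_1f_2$ has norm at most $1$ on $L^2\times L^2$, and at most $\Lambda$ on $L^1\times L^1$. By the Riesz–Thorin theorem, its norm on $L^s\times L^s$ is at most $\Lambda^{2/s-1}$. Choose $s<2$ so close to $2$ that $(1-\lambda)\Lambda^{2/s-1}\le s-1$. This choice does not depend on $\pi_1,\pi_2$. Writing $\bar f_i=\mathbb Ef_i(J_i)$, we get
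$$\begin{aligned}\mathbb E_\kappa f_1f_2&=\bar f_1\bar f_2+(1-\lambda)\,\mathbb E_{\kappa'}(f_1-\bar f_1)(f_2-\bar f_2)\\&\le\bar f_1\bar f_2+(s-1)\|f_1-\bar f_1\|_s\|f_2-\bar f_2\|_s .\end{aligned}$$
The martingale convexity inequality of Ricard and Xu [RX] says, in particular, that on any probability space
$$(\mathbb Ef)^2+(s-1)\|f-\mathbb Ef\|_s^2\le\|f\|_s^2\qquad(1<s\le2). \tag{6.2}$$
Cauchy–Schwarz and (6.2) now give (6.1). ∎

**Proposition 6.3 (products).** *Let $\delta>0$, and let $A_1,A_2$ be sets of positive integers. There is a set $S$ of primes with $|S|\ll_\delta\log(|A_1||A_2|)$ such that*
$$\log|A_1A_2|\ge\sum_{i=1}^2\big((\gamma_i-\delta)\log|A_i|+a_i\,m_S(A_i)\big).$$

*Proof.* Take $\eta$ and $s$ from Lemmas 6.1 and 6.2. Choose $\varepsilon_0>0$ with $(\varepsilon_0/\eta)^{2/s-1}\le\delta$.

Let $X_i$ be uniform on $A_i$. Let $h_{i,p}$ be the entropy of the law at the node containing $X_i$ at $p$. It is a function of $X_i$, and we write $\bar h_{i,p}$ for its mean. Put
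$$S=\{p:\bar h_{1,p}+\bar h_{2,p}\ge\varepsilon_0\}.$$
By (5.1), $|S|\le\varepsilon_0^{-1}\log(|A_1||A_2|)$.

Couple the valuation vectors of $X_1$ and $X_2$ sequentially, in increasing order of the primes. Use Lemma 6.2 at primes in $S$, and the independent coupling at all other primes. Every step satisfies (6.1). Consequently
$$\mathbb E\,f_1(X_1)f_2(X_2)\le\|f_1(X_1)\|_s\|f_2(X_2)\|_s\qquad\text{for all }f_1,f_2\ge0. \tag{6.3}$$
To see this, let $M_{i,l}=\mathbb E[f_i(X_i)^s\mid\text{the first $l$ valuations of }X_i]^{1/s}$. By (6.1), the product $M_{1,l}M_{2,l}$ is a supermartingale. Comparing its first and last terms gives (6.3).

We bound $\log|A_1A_2|\ge H(X_1X_2)$ by applying (2.3) to the valuation vectors. A prime $p\in S$ contributes at least
$$\sum_i\mathbb E\,\Phi_i(\pi_{p,X_i})-\delta(\bar h_{1,p}+\bar h_{2,p}),$$
where $\pi_{p,X_i}$ is taken in the tree of $A_i$.

Now let $p\notin S$, and put $h_*=\min(h_{1,p},h_{2,p})$. Given the earlier valuations, the entropy of the sum at $p$ is at least $h_{1,p}+h_{2,p}-h_*$. Together with Lemma 6.1, this shows that it is at least
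$$\theta_1h_{1,p}+\theta_2h_{2,p}-h_*\mathbf 1_{h_*>\eta}.$$
By (6.3) and the choice of $\varepsilon_0$,
$$\mathbb E\,h_*\mathbf 1_{h_*>\eta}\le\eta^{1-2/s}\,\mathbb E(h_{1,p}h_{2,p})^{1/s}\le\eta^{1-2/s}(\bar h_{1,p}\bar h_{2,p})^{1/s}\le\delta(\bar h_{1,p}+\bar h_{2,p}).$$
So $p$ contributes at least $\sum_i(\gamma_i+a_i-\delta)\bar h_{i,p}$. Sum over all primes, and use (5.1) and the definition of $m_S$. ∎

## 7. Proofs of the theorems

By passing to the positive or negative part of $A$ and changing signs, we may assume that $A$ consists of positive integers. This affects only the implied constants. Put $n=|A|$.

**Theorem 7.1.** *Let $u,u'>0$ satisfy $q(u)+q(u')\ge1$, in the notation of Lemma 2.2. Then, for every $\varepsilon>0$,*
$$\left(\frac{|A\pm A|}{n}\right)^{1/a(u)}\left(\frac{|AA|}{n}\right)^{1/a(u')}\gg_{u,u',\varepsilon} n^{1-\varepsilon}.$$

*Proof.* Put $q=q(u)$, $a=a(u)$ and $a'=a(u')$. The tuple $(\frac12,\frac12,\frac{a'}2,\frac{a'}2)$ is $(1-q)$-admissible. Given $\delta>0$, Proposition 6.3 provides $S$ with $|S|\ll_\delta\log n$ and
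$$\log(|AA|/n)\ge a'm_S(A)-2\delta\log n .$$
Apply Proposition 5.3 to the tuple $(\frac12,\frac12,\frac a2,\frac a2)$, with its error parameter sufficiently small in terms of $\delta$. This gives
$$\log(|A\pm A|/n)\ge a\big(\log n-m_S(A)\big)-\delta\log n-O_\delta(1).$$
Divide the two inequalities by $a'$ and $a$ respectively, and add them. The cost cancels, and taking $\delta$ small proves the theorem. ∎

**Proof of Theorem 1.1.** Take $u=u'=1/2$. Then $1+a=\log2/\log(3/2)$, so
$$a\log(1/q)=(1+a)\log3-2\log2=a\log2 .$$
Thus $q=1/2$, and Theorem 7.1 applies. It gives $|A\pm A||AA|\gg_\varepsilon n^{2+a-\varepsilon}$. Finally, $2+a=\log3/\log(3/2)=2.7095\ldots$. ∎

**Proof of Theorem 1.3.** As $u\to0$, we have $a(u)=1-O(u)$, and hence $q(u)\to1/4$. For $u'=7/3$,
$$a'=\frac{\log(17/3)}{\log(10/3)}-1=0.44073\ldots,$$
$$\log\frac1{q(u')}=\frac{(1+a')\log\frac{10}7-2\log\frac{17}{14}}{a'}<0.285<\log\frac43 .$$
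So $q(u')>3/4$ and $1/a'<2.27$. Apply Theorem 7.1 with this $u'$ and with $u$ sufficiently small in terms of $\varepsilon$. ∎

**Proof of Theorem 1.2.** Put $P_j=|jA||A^{(j)}|/n^2$, so that $P_1=1$. Fix $1\le j<k$. Take $q=1/2$ and the tuple $(\gamma,1-\gamma,a,0)$ of Lemma 2.3.

Apply Proposition 6.3 to $(A,A^{(j)})$. Since $|A^{(j)}|\le n^j$, we obtain $S$ with $|S|\ll_{k,\delta}\log n$ and
$$\log|A^{(j+1)}|\ge\gamma\log n+(1-\gamma)\log|A^{(j)}|+a\,m_S(A)-k\delta\log n .$$
Proposition 5.3, with $B=jA$ and a sufficiently small error parameter, gives
$$\log|(j+1)A|\ge(\gamma+a-\delta)\log n+(1-\gamma)\log|jA|-a\,m_S(A)-O_{k,\delta}(1).$$
Add these inequalities and multiply by $j+1=1/\gamma$. For every $\varepsilon>0$ we obtain
$$P_{j+1}^{\,j+1}\gg_{k,\varepsilon}n^{(1+\log j)\log2-\varepsilon}P_j^{\,j}.$$
Now multiply over $j=1,\dots,k-1$ and use $e^{k-1}(k-1)!\ge k^{k-1}$. The result is
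$$|kA||A^{(k)}|\gg_{k,\varepsilon}n^{2+(\log2)(1-1/k)\log k-\varepsilon}.$$
Since $\log2>2/3$ and $(\log k)/k\le1/e$, the exponent exceeds $1+\frac23\log k$ when $\varepsilon$ is small. ∎
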